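\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[textwidth=17cm, textheight=24cm, marginratio=1:1]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Slip}{Slip}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\brr}{br}
\DeclareMathOperator{\srr}{sr}
\DeclareMathOperator{\crr}{cr}
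\DeclareMathOperator{\rr}{r}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title{Saturable ideals and ranks of forms in three variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary condition, in terms of local cohomology, for a homogeneous ideal to be a limit of saturated ideals. For points in the plane the condition is also sufficient when the regularity of the saturation exceeds its initial degree by at most three. We deduce that recognising limits of saturated ideals is NP-hard already in three variables, even for the Hilbert function of general points, and that the locus of such limits requires equations of superpolynomial degree. We also prove that computing the Waring, border, smoothable or cactus rank of a ternary form is NP-hard.
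\end{abstract}

\maketitle

\section{Introduction}

Four general points of $\PP^2$ lie on a pencil of conics. When the points move onto the line $z=0$, the pencil tends to $z\cdot W$, where $W$ is a two-dimensional space of linear forms. Every choice of $W$ yields an ideal with the Hilbert function $(1,3,4,4,\ldots)$ of four general points. Yet only those $W$ which contain $z$ arise from a motion of the points.

Following Jelisiejew and Ma\'ndziuk, we call a homogeneous ideal \emph{saturable} if it is a limit of saturated ideals with the same Hilbert function. They posed the following problem.

\begin{problem}[{\cite[Problem~1.1]{JM}, see also \cite[\S7.3]{BB}}]\label{prob}
Determine which homogeneous ideals are saturable.
\end{problem}

For ideals of points the first nontrivial case is that of three variables. One may expect it to be tame: the Hilbert scheme of points of $\PP^2$ is smooth and irreducible, and the saturated ideals with a fixed Hilbert function are unobstructed. In this article we solve Problem~\ref{prob} for a large class of ideals in three variables, and we use the solution to show that the problem encodes arbitrary systems of homogeneous quadratic equations. We then show that the problem which motivates it, computing the ranks of a form, also becomes intractable in three variables.

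\subsection{Results}
Let $S=\kappa[x,y,z]$ with $\kappa$ algebraically closed, let $I\subseteq S$ be a homogeneous ideal with $\dim S/I=1$, and let $J=I^{\sat}$. The two local cohomology modules of $S/I$ are
\[
H^0_\mm(S/I)=J/I \qquad\text{and}\qquad C(J):=H^1_\mm(S/I)=H^1_\mm(S/J).
\]
The fiber obstruction group of \cite{JM} is $\Hom_S(J/I,C(J))_0$, see \cite[\S3.3]{JM}. By \cite[Theorem~1.2]{JM} it is nonzero if $I$ is saturable and not saturated. Informally, our observation is that an element $\varphi$ of this group cancels a quotient of $J/I$ against a submodule of $C(J)$. One should then repeat the test with $\ker\varphi$ and $\coker\varphi$. We write $N\preceq M$ if there is a sequence of degree zero homomorphisms
\[
\varphi_1\colon N\to M,\qquad \varphi_2\colon\ker\varphi_1\to\coker\varphi_1,\qquad\ldots,\qquad \varphi_s\colon\ker\varphi_{s-1}\to\coker\varphi_{s-1}
\]
with $\varphi_s$ injective.

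\begin{theorem}[Proposition~\ref{necessary}, Theorem~\ref{criterion}]\label{intro:criterion}
If $I$ is saturable, then $J/I\preceq C(J)$. The converse holds if, for some $e$, the scheme $V(J)$ lies on no curve of degree less than $e$ and imposes independent conditions on curves of degree $e+2$.
\end{theorem}

The first assertion holds in any number of variables. The hypothesis of the second involves only $J$, so for such $J$ we obtain all saturable ideals with saturation $J$, whatever their Hilbert function. We do not claim the converse outside this range.

Let $h_r(i)=\min\{r,\binom{i+2}{2}\}$ be the Hilbert function of $r$ general points. The saturable ideals with this Hilbert function form the component $\Slip_r$ of the multigraded Hilbert scheme $\Hilb^{h_r}$.

\begin{theorem}[Theorem~\ref{hardness}]\label{intro:hardness}
To every system of quadratic forms in $q$ variables one can attach an explicit ideal $I\subseteq\kappa[x,y,z]$ with Hilbert function $h_r$, where $r=O(q^6)$, such that $I$ is saturable if and only if the forms have a common zero in $\PP^{q-1}$. Deciding whether an ideal of $\mathbb{Q}[x,y,z]$ with Hilbert function $h_r$ lies in $\Slip_r$ is NP-hard.
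\end{theorem}

Consequently, unless $\mathrm{P}=\mathrm{NP}$, no test that runs in polynomial time characterises saturable ideals in the plane. The following variant needs no assumption from complexity theory.

\begin{corollary}[Corollary~\ref{equations}]
In characteristic zero there is a constant $c>0$ such that, for infinitely many $r$, the subset $\Slip_r\subseteq\Hilb^{h_r}$ is not cut out by equations of degree less than $2^{c\,r^{1/6}}$ in the Pl\"ucker coordinates of $I_1,\ldots,I_{r+1}$.
\end{corollary}

\subsection{Ranks of ternary forms}
The Waring rank and the border rank of a binary form are computed in polynomial time by Sylvester's algorithm \cite{CS}. We show that, unless $\mathrm{P}=\mathrm{NP}$, there is no such algorithm in three variables. We write $\rr$, $\srr$, $\crr$, $\brr$ for the rank, smoothable rank, cactus rank and border rank over $\mathbb{C}$.

\begin{theorem}[Theorem~\ref{ranks}]\label{intro:ranks}
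Given an integer $n\geq7$ and a graph $G$ with $a\geq\binom n2$ edges, one can compute in polynomial time a rational ternary form $F$ of degree $2a^2+a+n-4$ and an integer $r$ such that each of the inequalities
\[
\rr(F)\leq r,\qquad \srr(F)\leq r,\qquad \crr(F)\leq r,\qquad \brr(F)\leq r
\]
holds if and only if $G$ has a clique of size $n$. Hence computing any of these ranks for ternary forms is NP-hard.
\end{theorem}

In both hardness theorems polynomials are given by the list of \emph{all} their coefficients, so the difficulty does not come from a succinct encoding.

\subsection{Motivation from border apolarity}
By border apolarity \cite{BB}, we have $\brr(F)\leq r$ exactly when $F^\perp$ contains an ideal from $\Slip_r$. The method has two steps. First one finds the ideals $I\subseteq F^\perp$ with Hilbert function $h_r$, and then one tests whether they lie in $\Slip_r$. The second step is regarded as the main obstacle \cite{Man26, JJ}, and Theorem~\ref{intro:hardness} shows that it is NP-hard even where smoothability plays no role. The proof of Theorem~\ref{intro:ranks} shows that deciding whether the first step produces any ideal is NP-hard too.

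\subsection{Previous work}
Necessary conditions for saturability or for membership in $\Slip$ are given in \cite{Man22, JM, Man23, JRS, Man26}. The paper \cite{JM} also decides saturability for the Hilbert functions $(1,d,d,\ldots)$ with $d\leq5$. The closest predecessor of the converse in Theorem~\ref{intro:criterion} is Ma\'ndziuk's sufficient condition in the plane \cite[Theorem~1.3]{Man22}, which concerns ideals that differ from their saturation in a single degree. Tensor rank and Waring rank are known to be NP-hard \cite{Has, HL, Shi}, by reductions in which the number of variables grows. We know of no earlier hardness result for a fixed number of variables.

Several of our tools are borrowed. Sequences such as $\varphi_1,\varphi_2,\ldots$ are familiar from complete collineations and complete complexes \cite{KR}, and they are related to degenerations in derived categories \cite{JSZ}. The use of local cohomology of a family over a discrete valuation ring follows the theory of triads of space curves \cite{HMP}. Encoding equations by low rank matrices is standard, see \cite{BFS}, and the embedding of module categories in the proof of Theorem~\ref{hardness} is Brenner's \cite{Bre}. In \S\ref{sec:ranks} we use Schwarzenberger's bundles \cite{Sch} and the relation between secant varieties of a curve and subbundles of rank two bundles \cite{LN}. The last step of the lower bound there adapts the proof of Bogomolov's restriction theorem \cite[\S7.3]{HuL}.

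\section{General results on saturable ideals}

\subsection{Conventions and notation}
Throughout, $\kappa$ is an algebraically closed field, $S=\kappa[x,y,z]$ is standard graded and $\mm=S_+$. Ideals are homogeneous, and homomorphisms of graded modules have degree zero. By the Hilbert function of $I$ we mean that of $S/I$. We put $R=\kappa[[t]]$ and $K=\kappa((t))$, and we denote base change by subscripts.

The scheme $\Hilb^H$ parameterizes ideals with Hilbert function $H$ \cite{HS}. Its saturated locus is open and is compatible with field extensions \cite[Theorem~1.4 and \S2.2]{JM}. An ideal is \emph{saturable} if it lies in the closure of this locus. Taking closures commutes with field extensions, so saturability does not depend on the field. Since $\Hilb^r(\PP^2)$ is irreducible \cite{Fog}, the saturable locus of $\Hilb^{h_r}$ equals the closure $\Slip_r$ of the locus of radical ideals, see \cite[Remark~5.1]{JM}.

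If $J$ is the saturated ideal of a finite scheme with ideal sheaf $\cI$, then $C(J)=\bigoplus_d H^1(\cI(d))$. If $C(J)_d=0$, then $C(J)_{d'}=0$ for all $d'\geq d$.

\subsection{Complete embeddings}

\begin{definition}
Let $N$ and $M$ be objects of an abelian category. A \emph{complete embedding of length $s$} of $N$ into $M$ is a sequence of morphisms $\varphi_1\colon N\to M$ and $\varphi_j\colon\ker\varphi_{j-1}\to\coker\varphi_{j-1}$ for $2\leq j\leq s$, such that $\ker\varphi_s=0$. Length zero means that $N=0$. We write $N\preceq M$ if a complete embedding exists.
\end{definition}

Equivalently, $N\preceq M$ if there are filtrations
\begin{equation}\label{filtrations}
N=N^0\supseteq\cdots\supseteq N^s=0,\qquad 0=M^0\subseteq\cdots\subseteq M^s\subseteq M,\qquad N^{j-1}/N^j\simeq M^j/M^{j-1}.
\end{equation}
Here $N^j=\ker\varphi_j$ and $M/M^j=\coker\varphi_j$.

\begin{lemma}\label{functor}
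If $\Psi$ is an exact and fully faithful functor between abelian categories, then $N\preceq M$ if and only if $\Psi(N)\preceq\Psi(M)$.
\end{lemma}
\begin{proof}
The functor is bijective on morphisms and commutes with kernels and cokernels. Use induction on the length.
\end{proof}

\subsection{The necessary condition}

\begin{proposition}\label{necessary}
Let $I$ be a saturable ideal in a standard graded polynomial ring over $\kappa$, and let $J=I^{\sat}$. Then $J/I\preceq C(J)$.
\end{proposition}
\begin{proof}
In this proof $S$ may have any number of variables. Choose a curve through $[I]$ that meets the saturated locus. It yields a graded quotient $A$ of $S_R$ which is flat over $R$ and satisfies $A/tA=S/I$ and $H^0_\mm(A_K)=0$. As $A\subseteq A_K$, also $H^0_\mm(A)=0$. Thus for $T=H^1_\mm(A)$ we have an exact sequence
\[
0\to J/I\to T\xrightarrow{\ t\ }T\to C(J).
\]
Identify $N=J/I$ with $\ker t$. Let $N^j=N\cap t^jT$, and let $M^j$ be the image of $\ker t^j$ in $T/tT\subseteq C(J)$. The module $\ker t^j$ maps onto $N^{j-1}/N^j$ by multiplication by $t^{j-1}$, and it maps onto $M^j/M^{j-1}$ by reduction modulo $t$. Both maps have kernel $\ker t^j\cap(\ker t^{j-1}+tT)$, so the two quotients are isomorphic.

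Each $T_d$ is a quotient of $H^0(\Proj A,\OO(d))$, hence a finitely generated $R$-module. Therefore $\bigcap_jt^jT=0$. Since $N$ has finite length, $N^s=0$ for large $s$, and we obtain \eqref{filtrations}.
\end{proof}

\section{Main results}

In this section $I\subseteq S$ is an ideal with $\dim S/I=1$. We write $J=I^{\sat}$, and $\cI$ is the ideal sheaf of $Z=V(J)$. For an integer $e\geq1$ we consider the condition
\begin{equation}\label{window}
J_{e-1}=0\qquad\text{and}\qquad C(J)_{e+2}=0.
\end{equation}
We first prove the criterion under this condition. Then we construct ideals that satisfy it and have prescribed local cohomology.

\subsection{Modules in two degrees}\label{ssec:beilinson}
Let $\cK$ be the category of finite-dimensional graded $S$-modules concentrated in degrees $e$ and $e+1$. These are the representations of the quiver with two vertices and three parallel arrows, so $\Ext^2_{\cK}$ vanishes. For a bounded complex $E$ of coherent sheaves on $\PP^2$ put
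\[
\Theta(E)=\mathbf{R}\Gamma(E(e))\oplus\mathbf{R}\Gamma(E(e+1))\in D^b(\cK).
\]
For $M\in\cK$ let $\Phi(M)$ be the complex
\[
M_e\otimes S_1\otimes\OO(-e-1)\longrightarrow \big(M_e\otimes\OO(-e)\big)\oplus\big(M_{e+1}\otimes\OO(-e-1)\big)
\]
in cohomological degrees $-1$ and $0$. Its components are the multiplication $S_1\otimes\OO(-e-1)\to\OO(-e)$ and minus the multiplication $M_e\otimes S_1\to M_{e+1}$. We extend $\Phi$ to complexes by totalisation.

The complex $\Theta\Phi(M)$ is the standard projective resolution of $M$. Hence there is a natural quasi-isomorphism $\Theta\Phi(M^\bullet)\to M^\bullet$ for every bounded complex $M^\bullet$. The same holds over $R$ for complexes of $R$-free modules, compatibly with reduction modulo $t$.

By Beilinson's theorem \cite{Bei}, the bundles $\OO(-e-1),\OO(-e),\OO(-e+1)$ form a full strong exceptional collection. So the first two generate the subcategory $\{E\mid\mathbf{R}\Gamma(E(e-1))=0\}$ of $D^b(\PP^2)$, and $\Theta$ is an equivalence from this subcategory to $D^b(\cK)$ with inverse $\Phi$.

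\subsection{The criterion}
The key point is that every element of the fiber obstruction group can be integrated.

\begin{proposition}\label{step}
Assume that \eqref{window} holds and that $I_d=J_d$ for $d\geq e+2$. Let $\varphi\colon J/I\to C(J)$ be a homomorphism. Then there is an ideal $\mathbf{I}\subseteq S_R$ such that $S_R/\mathbf{I}$ is flat over $R$, the special fiber is $I$, and the generic fiber $I'$ has the following properties. Its saturation $J'$ satisfies \eqref{window}, and
\[
J'/I'\simeq(\ker\varphi)_K,\qquad C(J')_{\geq e}\simeq\big((\coker\varphi)_{\geq e}\big)_K.
\]
\end{proposition}
\begin{proof}
Let $A=J_e\oplus J_{e+1}$ and $B=C(J)_{\geq e}$. These modules and $J/I$ are objects of $\cK$. Let $\psi$ be the composition $A\to J/I\to B$.

\emph{Step 1: a sheaf determined by $A$ and $B$.}
Let $U=H^1(\cI(e-1))$. By Serre duality $U=\Ext^1(\cI,\OO(-e-2))^\vee$, so there is a universal extension
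\begin{equation}\label{universal}
0\to U\otimes\OO(-e-2)\to P\to\cI\to0,
\end{equation}
whose connecting map $H^1(\cI(e-1))\to U\otimes H^2(\OO(-3))$ is bijective. The groups $H^0(\cI(e-1))$ and $H^2(\cI(e-1))$ vanish, so $\mathbf{R}\Gamma(P(e-1))=0$.

Since $\Theta(\OO(-e-2))=0$, we have $\Theta(P)=\Theta(\cI)$. This complex has cohomology $A$ in degree $0$ and $B$ in degree $1$. As $\Ext^2_{\cK}(B,A)=0$, it is isomorphic to $A\oplus B[-1]$ by a map inducing the identity on cohomology. By \S\ref{ssec:beilinson} this map comes from an isomorphism $\Phi(A\oplus B[-1])\simeq P$, which we fix.

\emph{Step 2: deforming $P$.}
Let $M^\bullet$ be the complex $t\psi\colon A_R\to B_R$ in degrees $0$ and $1$. Then $\Phi(M^\bullet)$ is a complex of vector bundles on $\PP^2_R$. Its restriction to $t=0$ has a single cohomology sheaf, namely $P$ in degree zero. Apply the long exact sequence for multiplication by $t$ and Nakayama's lemma. We find that $\Phi(M^\bullet)$ also has a single cohomology sheaf $\cP$, that $\cP$ is flat over $R$, and that $\cP/t\cP=P$.

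\emph{Step 3: deforming $Z$.}
We have $H^1(P(e+2))=H^1(\cI(e+2))=0$, so the first map of \eqref{universal} lifts to a map $U\otimes\OO_{\PP^2_R}(-e-2)\to\cP$. The lift is injective on the special fiber. Hence it is injective, its cokernel $\cE$ is flat over $R$, and $\cE/t\cE=\cI$.

The sheaf $\cE$ is invertible at all points of $\PP^2_\kappa\setminus Z$. Its double dual is reflexive of rank one on the regular scheme $\PP^2_R$, hence invertible. It is trivial on $\PP^2_\kappa\setminus Z$, hence trivial. The resulting map $\cE\to\OO_{\PP^2_R}$ restricts on the special fiber to a nonzero map $\cI\to\OO$, which after rescaling is the inclusion. So $\cE$ is the ideal sheaf of a flat deformation of $Z$.

\emph{Step 4: deforming $I$.}
We have $\Theta(\cE)=\Theta(\cP)\simeq M^\bullet$, compatibly with reduction modulo $t$. In particular,
\begin{equation}\label{cohomology}
\bigoplus_{d=e,e+1}H^0(\cE(d))\simeq(\ker\psi)_R,\qquad \bigoplus_{d=e,e+1}H^1(\cE_K(d))\simeq(\coker\psi)_K,
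\end{equation}
and restriction of sections to $t=0$ is the natural map $(\ker\psi)_R\to A$. Now $I_e\oplus I_{e+1}$ is a submodule of $\ker\psi$. Using \eqref{cohomology}, we define a submodule $\mathbf{I}$ of $\bigoplus_dH^0(\cE(d))\subseteq S_R$ by
\[
\mathbf{I}_d=0\quad(d<e),\qquad \mathbf{I}_d=(I_d)_R\quad(d=e,e+1),\qquad \mathbf{I}_d=H^0(\cE(d))\quad(d\geq e+2).
\]
For every $d$ the map $\mathbf{I}_d/t\mathbf{I}_d\to S_d$ is injective with image $I_d$. For $d\geq e+2$ this follows from $H^1(\cI(d))=0$. Hence $S_R/\mathbf{I}$ is flat with special fiber $S/I$.

The saturation of the generic fiber is $J'=\bigoplus_dH^0(\cE_K(d))$. It satisfies \eqref{window} by semicontinuity, and \eqref{cohomology} gives the two required isomorphisms.
\end{proof}

\begin{theorem}\label{criterion}
Assume that \eqref{window} holds. Then $I$ is saturable if and only if $J/I\preceq C(J)$.
\end{theorem}
\begin{proof}
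One implication is Proposition~\ref{necessary}. For the other we use induction on the length $s$ of a complete embedding $(\varphi_1,\ldots,\varphi_s)$, for all algebraically closed fields at once. If $s=0$, then $I$ is saturated.

Let $s>0$. By \eqref{filtrations} the Hilbert function of $J/I$ is bounded by that of $C(J)$, so $I_d=J_d$ for $d\geq e+2$. Apply Proposition~\ref{step} to $\varphi_1$. The module $\ker\varphi_1$ lives in degrees at least $e$, so $(\varphi_2,\ldots,\varphi_s)$ induces a complete embedding of $J'/I'$ into $C(J')_{\geq e}$, and hence into $C(J')$. By induction $I'$ is saturable over the algebraic closure of $K$. Thus the morphism $\Spec R\to\Hilb^H$ given by $\mathbf{I}$ sends the generic point to the saturable locus. This locus is closed, so it contains $[I]$.
\end{proof}

\subsection{Ideals attached to pairs of modules}
Let $\kappa\langle\alpha,\beta\rangle$ be the free associative algebra. For a finite-dimensional module $M$ over it, consider the surjection
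\[
\mu_M\colon S_1^\vee\otimes M^{\oplus2}\to M,\qquad \xi\otimes(m_1,m_2)\mapsto\xi(x)m_1+\xi(y)m_2+\xi(z)(\alpha m_1+\beta m_2).
\]
Define $\Psi(M)\in\cK$ by $\Psi(M)_e=\ker\mu_M$ and $\Psi(M)_{e+1}=M^{\oplus2}$, with linear forms acting by contraction. The two spaces have dimensions $5\dim M$ and $2\dim M$.

\begin{lemma}\label{Psi}
The functor $\Psi$ is exact and fully faithful, and $\Psi(M)$ is generated in degree $e$.
\end{lemma}
\begin{proof}
Exactness follows from the surjectivity of $\mu_M$, and faithfulness is clear. Let $x^\vee,y^\vee,z^\vee$ be the dual basis of $S_1^\vee$, and let $(f_e,f_{e+1})\colon\Psi(M)\to\Psi(M')$ be a homomorphism. It commutes with contractions, so $f_e$ is the restriction of $\id\otimes f_{e+1}$. Hence there is a linear map $f\colon M\to M'$ with $f\circ\mu_M=\mu_{M'}\circ(\id\otimes f_{e+1})$. Taking $\xi=x^\vee$ and $\xi=y^\vee$ gives $f_{e+1}=f\oplus f$. Taking $\xi=z^\vee$ then shows that $f$ commutes with $\alpha$ and $\beta$.

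Finally, $z^\vee\otimes(m_1,m_2)-x^\vee\otimes(\alpha m_1+\beta m_2,0)$ lies in $\ker\mu_M$, and $z$ maps it to $(m_1,m_2)$.
\end{proof}

\begin{proposition}\label{pairs}
Let $N$ and $M$ be $\kappa\langle\alpha,\beta\rangle$-modules of the same dimension $m\geq1$, and let $r=\binom{13m}{2}$. There is an ideal $I(N,M)\subseteq S$ with Hilbert function $h_r$ which is saturable if and only if $N\preceq M$. If the modules are given by rational matrices, then rational generators of $I(N,M)$ can be computed in polynomial time.
\end{proposition}
\begin{proof}
Put $e=13m-2$. Let $F_0=S(-e)^{5m}\oplus(M\otimes S(-e-3))$. Let $\varepsilon_1,\ldots,\varepsilon_{5m}$ be the basis of the first summand and let $\eta_1,\ldots,\eta_m$ be a basis of $M$. Map $F_1=S(-e-4)^{2m}\oplus S(-e-2)^{4m-1}$ to $F_0$ by sending its basis to the elements
\begin{equation}\label{matrix}
\begin{aligned}
&y^4\varepsilon_i+x\eta_i+z\,\alpha\eta_i,\qquad y\eta_i+x^4\varepsilon_{i+1}+z\,\beta\eta_i&&(1\leq i\leq m),\\
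&y^2\varepsilon_j+x^2\varepsilon_{j+1}&&(m<j<5m).
\end{aligned}
\end{equation}
Order the basis of $F_0$ as $\varepsilon_1,\eta_1,\ldots,\varepsilon_m,\eta_m,\varepsilon_{m+1},\ldots,\varepsilon_{5m}$. Modulo $z$, the $6m\times(6m-1)$ matrix \eqref{matrix} is then bidiagonal, with powers of $y$ on one diagonal and powers of $x$ on the other. Deleting the first or the last row gives the minors $x^e$ and $y^e$. So the maximal minors of \eqref{matrix} have no common zero on the line $z=0$, and they define a finite scheme $Z$. By the Hilbert--Burch theorem they generate a saturated ideal $J$ with resolution
\[
0\to F_1\to F_0\to J\to0.
\]
In particular $J_{e-1}=0$, $\dim J_e=5m$ and $J_{e+1}=S_1\otimes J_e$.

The space $C(J)_d$ is the kernel of $H^2(\widetilde{F}_1(d))\to H^2(\widetilde{F}_0(d))$. For $d\geq e$ only the summands generated in degrees $e+3$ and $e+4$ contribute. We have $H^2(\OO(-4))=S_1^\vee$ and $H^2(\OO(-3))=\kappa$. So the map is $\mu_M$ for $d=e$, it is $M^{\oplus2}\to0$ for $d=e+1$, and its source is zero for $d\geq e+2$. Therefore
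\[
C(J)_{\geq e}\simeq\Psi(M)
\]
and \eqref{window} holds. Moreover $\chi(\cI(e))=5m-5m=0$, so $Z$ has degree $\binom{e+2}{2}=r$.

Choose a linear isomorphism $J_e\to\Psi(N)_e$. Since $J_{e+1}=S_1\otimes J_e$, it extends to a homomorphism $J\to\Psi(N)$, which is surjective by Lemma~\ref{Psi}. Let $I=I(N,M)$ be its kernel. Then $I_d=0$ for $d\leq e$ and $I_d=J_d$ for $d\geq e+2$, while
\[
\dim I_{e+1}=15m-2m=e+2=\dim S_{e+1}-r.
\]
So $I$ has Hilbert function $h_r$ and saturation $J$, and $J/I\simeq\Psi(N)$. By Theorem~\ref{criterion}, the ideal $I$ is saturable if and only if $\Psi(N)\preceq\Psi(M)$. By Lemmas~\ref{functor} and~\ref{Psi} this means that $N\preceq M$.

The ideal $I$ is generated in degrees at most $e+3$. The minors of \eqref{matrix} are found in polynomial time by interpolation, and the rest of the construction is linear algebra.
\end{proof}

\subsection{Systems of quadrics}
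Let $\Lambda$ be a nonzero linear space of $q\times q$ matrices. Consider the quiver with vertices $0,1$ and arrows $a_1,\ldots,a_q,b_1,\ldots,b_{q-1}$ from $0$ to $1$. Let $f_1,\ldots,f_q$ be the standard basis of $\kappa^q$. We define two representations with the same dimension vector.
\begin{itemize}
\item $M_\Lambda$ has spaces $M_0=\Lambda$ and $M_1=\kappa^q$. The arrow $a_i$ sends a matrix to its $i$-th column, and all $b_j$ act by zero.
\item $N_\Lambda$ has spaces $N_0=\kappa^{\dim\Lambda}$ and $N_1=\kappa^q$. All $a_i$ act by zero, and $b_j$ sends $(c_1,c_2,\ldots)$ to $c_1f_j$.
\end{itemize}

\begin{lemma}\label{rankone}
We have $N_\Lambda\preceq M_\Lambda$ if and only if $\Lambda$ contains a matrix of rank one.
\end{lemma}
\begin{proof}
Suppose that filtrations \eqref{filtrations} exist. Comparing dimensions gives $M^s=M_\Lambda$. Every arrow acts by zero on one of the two representations, so it acts by zero on each quotient $N^{j-1}/N^j\simeq M^j/M^{j-1}$. Let $j$ be minimal with $M^j_0\neq0$. Then $N^{j-1}_0=N_0$, so $N^{j-1}_1$ contains $f_1,\ldots,f_{q-1}$. Hence
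\[
\dim M^{j-1}_1=\dim N_1/N^{j-1}_1\leq1.
\]
All columns of a nonzero matrix in $M^j_0$ lie in $M^{j-1}_1$, so this matrix has rank one.

Conversely, let $\lambda\in\Lambda$ have rank one. Put $W=\langle f_1,\ldots,f_{q-1}\rangle$ and $H=\{c_1=0\}\subseteq N_0$. Consider the chains of subrepresentations
\begin{gather*}
(N_0,N_1)\supseteq(N_0,W)\supseteq(H,W)\supseteq(H,0)\supseteq0,\\
0\subseteq(0,\im\lambda)\subseteq(\kappa\lambda,\im\lambda)\subseteq(\kappa\lambda,\kappa^q)\subseteq(\Lambda,\kappa^q).
\end{gather*}
In both chains the successive quotients have dimension vectors $(0,1)$, $(1,0)$, $(0,q-1)$, $(\dim\Lambda-1,0)$. Each quotient is supported at one vertex, so corresponding quotients are isomorphic.
\end{proof}

\begin{theorem}\label{hardness}
To every system of quadratic forms in $q$ variables over $\kappa$ one can attach an ideal $I\subseteq S$ with Hilbert function $h_r$, where $r=O(q^6)$, such that $I$ is saturable if and only if the forms have a common zero in $\PP^{q-1}$. For rational forms the ideal is rational and is computed in polynomial time. Deciding whether a rational ideal with Hilbert function $h_r$ lies in $\Slip_r$ is NP-hard.
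\end{theorem}
\begin{proof}
Replace each form $\sum_{i\leq j}c_{ij}v_iv_j$ by the linear equation $\sum_{i\leq j}c_{ij}\lambda_{ij}=0$ on symmetric matrices, and let $\Lambda$ be the space of solutions. A symmetric matrix of rank one is a multiple of some $vv^{\mathsf T}$. So $\Lambda$ contains a matrix of rank one exactly when the forms have a common zero. If $\Lambda=0$, there is no common zero, and we replace the system by the forms $v_1^2,v_2^2$ in two variables. Thus we may assume that $\Lambda\neq0$.

A representation of our quiver is a vector space $V=V_0\oplus V_1$ with $p=2q$ endomorphisms $T_1,\ldots,T_p$, namely the arrows and the projection onto $V_0$. Make $V^{\oplus(p+2)}$ into a $\kappa\langle\alpha,\beta\rangle$-module by
\begin{align*}
\alpha(w_0,\ldots,w_{p+1})&=(w_1,\ldots,w_{p+1},0),\\
\beta(w_0,\ldots,w_{p+1})&=(0,\ w_0,\ w_1+T_1w_0,\ \ldots,\ w_p+T_pw_{p-1}).
\end{align*}
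This defines an exact and faithful functor, and we check that it is full. The kernels of $\alpha^j$ and $\beta^j$ are the sums of the first $j$ and of the last $j$ summands, respectively. So every homomorphism is block diagonal. Commuting with $\alpha$ forces the blocks to be equal, and commuting with $\beta$ forces them to commute with all $T_i$.

Let $N$ and $M$ be the images of $N_\Lambda$ and $M_\Lambda$ under this functor. They have dimension $m=(2q+2)(q+\dim\Lambda)=O(q^3)$. By Lemmas~\ref{functor} and~\ref{rankone} and Proposition~\ref{pairs}, the ideal $I=I(N,M)$ has the required properties.

Finally, for integers $c_1,\ldots,c_q$ the forms $v_i^2-v_1^2$ and $v_1\sum_ic_iv_i$ have a common zero exactly when $\sum_i\pm c_i=0$ for some choice of signs. This is the NP-complete partition problem \cite{Kar}.
\end{proof}

\section{Examples}

\subsection{Four points}
We return to the example from the introduction. Let $J=(z,f)$, where $f\in\kappa[x,y]_4$ is nonzero. An ideal with Hilbert function $h_4$ and saturation $J$ has the form $I=zW\oplus J_{\geq3}$ with $W\subseteq S_1$ two-dimensional. Condition \eqref{window} holds for $e=1$.

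The module $J/I$ is cyclic of length two, and $W$ is the linear part of its annihilator. The module $C(J)_{\geq1}$ is a shift of the dual of $S/(z,x^2,xy,y^2)$, and its socle lies in degree two. Hence every nonzero homomorphism $J/I\to C(J)$ is injective, and one exists exactly when $z\in W$. Theorem~\ref{criterion} recovers the known fact that $I$ is saturable if and only if $z^2\in I$.

\subsection{A curve that meets $\Slip$ in many points}
In this subsection $\kappa$ has characteristic zero. By an \emph{equation} on $\Hilb^{h_r}$ we mean a multihomogeneous polynomial in the Pl\"ucker coordinates of the subspaces $I_d\subseteq S_d$ for $d\leq r+1$.

\begin{corollary}\label{equations}
There is a constant $c>0$ such that, for infinitely many $r$, every set of equations which cuts out $\Slip_r\subseteq\Hilb^{h_r}$ set-theoretically contains an equation of degree at least $2^{c\,r^{1/6}}$.
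\end{corollary}
\begin{proof}
For $s\in\kappa$ consider the forms
\[
v_2^2-v_1^2,\quad\ldots,\quad v_q^2-v_1^2,\quad v_1(v_2+2v_3+\cdots+2^{q-2}v_q-sv_1).
\]
They have a common zero for exactly $2^{q-1}$ values of $s$. Solving for $\lambda_{12},\lambda_{22},\ldots,\lambda_{qq}$, we get a basis of $\Lambda$ whose entries have degree at most one in $s$. Apply the construction from Theorem~\ref{hardness}. The module $N$ does not depend on $s$, and the maximal minors of \eqref{matrix} have degree at most $2m$ in $s$. We use the same isomorphism $\langle\varepsilon_1,\ldots,\varepsilon_{5m}\rangle\simeq\Psi(N)_e$ for all $s$ and obtain ideals $I(s)\subseteq J(s)$.

The variable $z$ is a nonzerodivisor on $S/J(s)$, and the minors modulo $z$ do not depend on $s$. Therefore a fixed list of products of a monomial and a minor is a basis of $J(s)_d$ for all $s$. Fixed linear combinations of these products form a basis of $I(s)_d$. So for $d\leq r+1$ the Pl\"ucker coordinates of $I(s)_d$ are polynomials in $s$ of degree at most $2m\dim S_{r+1}=q^{O(1)}$.

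Not all $I(s)$ lie in $\Slip_r$, so one of the given equations restricts to a nonzero polynomial in $s$. This polynomial has at least $2^{q-1}$ roots, so the equation has degree at least $2^{q-1}/q^{O(1)}$. Since $q\leq r=O(q^6)$, the claim follows.
\end{proof}

\section{Ranks of ternary forms}\label{sec:ranks}

In this section $\kappa=\mathbb{C}$. We view a ternary form $F$ of degree $d$ as a linear functional on $S_d$, so that $F^\perp_i=\{f\in S_i\mid F(fS_{d-i})=0\}$. The cactus rank $\crr(F)$ is the least degree of a finite scheme $Z\subseteq\PP^2$ with $F(I(Z)_d)=0$. Requiring $Z$ to be smoothable or reduced gives $\srr(F)$ or $\rr(F)$, respectively. The border rank $\brr(F)$ is the least $r$ such that $F$ is a limit of forms of rank at most $r$. All finite subschemes of the plane are smoothable \cite{Fog}, so the standard inequalities (see \cite[\S5]{JM}) read
\begin{equation}\label{chain}
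\brr(F)\leq\srr(F)=\crr(F)\leq\rr(F).
\end{equation}
By weak border apolarity \cite[Theorem~1.2]{BB}, if $\brr(F)\leq r$, then $F^\perp$ contains an ideal with Hilbert function $h_r$.

Fix $n\geq7$ and a simple graph $G$ with $a\geq\binom n2$ edges. Put
\[
k=a^2,\qquad D=k+n-1,\qquad d=D+k+a-3,\qquad r=aD-\binom n2.
\]

\subsection{Cliques and the Schwarzenberger bundle}
Let $B_j$ be the space of binary forms of degree $j$, written as polynomials in $u$ of degree at most $j$. We identify the point $(x:y:z)$ with the unordered pair of roots of $xu^2-yu+z\in B_2$ in $\mathbb{C}\cup\{\infty\}$. Multiplication by this quadric defines a rank two bundle $\cG$:
\[
0\to B_{n-2}\otimes\OO(-1)\to B_n\otimes\OO\to\cG\to0.
\]
From this sequence we read off the following facts.
\begin{itemize}
\item We have $c_1(\cG)=n-1$ and $c_2(\cG)=\binom n2$.
\item The module $\bigoplus_jH^0(\cG(j))$ is generated by $H^0(\cG)=B_n$. In particular $H^0(\cG(-1))=0$.
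\item We have $H^1(\cG(j))=H^2(\cG(j))=0$ for $j\geq-1$. By Serre duality $H^1(\cG(j))=0$ also for $j\leq-n-1$.
\end{itemize}
The zero scheme $W_A$ of a nonzero section $A\in B_n$ parameterizes the quadrics dividing $A$. It is finite of degree $\binom n2$.

At a pair $\{u_1,u_2\}$ of distinct complex numbers, the fiber of $\cG$ is identified with $\mathbb{C}^2$ by $A\mapsto(A(u_1),A(u_2))$. At $\{0,\infty\}$ the fiber is $B_n/\langle u,\ldots,u^{n-1}\rangle$. For $A,A'\in B_n$ we normalise $A\wedge A'\in H^0(\det\cG)=S_{n-1}$ to be the determinant of the coefficient vectors of $A$, $A'$ and $u^i(xu^2-yu+z)$ for $0\leq i\leq n-2$.

Label the vertices $v$ of $G$ by the first prime numbers $p_v$. Let $\Sigma$ be the set of the $a$ products $p_vp_{v'}$ over all edges $vv'$, and put
\[
g=\prod_{\lambda\in\Sigma}(z-\lambda x),\qquad X=V(g)\subseteq\PP^2.
\]
The line $X_\lambda=V(z-\lambda x)$ consists of the pairs with $u_1u_2=\lambda$ and of the point $\{0,\infty\}$. This point is the only singular point of $X$. A \emph{clique polynomial} is a product $A=\prod_v(u-p_v)$ over a clique of size $n$. For such $A$, the scheme $W_A$ consists of $\binom n2$ reduced points of $X$. The converse holds in the following form.

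\begin{lemma}\label{clique}
If $W_A$ is a subscheme of $X$ for some nonzero $A\in B_n$, then $G$ has a clique of size $n$.
\end{lemma}
\begin{proof}
Let $u_1,\ldots,u_n$ be the roots of $A$ with multiplicities, so $\{u_i,u_j\}\in X$ for $i\neq j$. If one root were $0$, all others would be $\infty$, and conversely. But $\{0,0\}$ and $\{\infty,\infty\}$ do not lie on $X$. So all roots lie in $\mathbb{C}^*$, and $u_iu_j\in\Sigma$ for $i\neq j$.

No root has multiplicity three or more. Indeed, over $\mathbb{C}[\epsilon]/(\epsilon^2)$ the quadric $(u-u_1)(u-u_1-\epsilon)$ divides $(u-u_1)^3$. For such a root it would give a tangent vector to $W_A$, hence to the unique line $X_\lambda$ through $\{u_1,u_1\}$. This is impossible, as $u_1(u_1+\epsilon)\neq\lambda$.

The identity $u_i^2=(u_iu_j)(u_iu_l)/(u_ju_l)$ shows that the roots are real and that $|u_i|=\prod_vp_v^{\nu_{iv}}$ with $\nu_{iv}\in\frac12\mathbb{Z}$. The roots have the same sign, since their products are positive. For $i\neq j$ the vector $\nu_i+\nu_j$ is the indicator vector of an edge. In particular $\sum_v\nu_{iv}=1$ for all $i$.

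Fix $v$. The numbers $\nu_{1v},\ldots,\nu_{nv}$ have pairwise sums in $\{0,1\}$. So any two of them differ by $0$ or $\pm1$, and a repeated value must be $0$ or $\frac12$. This leaves two cases:
\begin{enumerate}
\item all are $0$, except at most one which equals $1$;
\item all are $\frac12$, except at most one which equals $-\frac12$.
\end{enumerate}
Let $h$ be the number of vertices in the second case. It is even, because $\sum_v\nu_{1v}$ is an integer. Summing all $\nu_{iv}$ gives $n\geq h(\frac n2-1)$, so $h\leq2$ as $n\geq7$.

If $h=2$, then at least $n-2$ of the vectors $\nu_i$ have the entry $\frac12$ at both these vertices, and hence zero elsewhere. This gives a root of multiplicity at least $n-2$, a contradiction. So $h=0$. Then every $\nu_i$ is the indicator vector of a vertex, and these vertices form a clique of size $n$.
\end{proof}

\subsection{Construction of the form}
Let $\ell=x+y+z$. For a positive integer $\tau$ put
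\[
\sigma=x^k\cdot u^n+\tau\ell^k\cdot1\in H^0(\cG(k)).
\]

\begin{lemma}\label{sigma}
One can compute in polynomial time an integer $\tau$ with the following properties. The section $\sigma$ has no zeros on $X$. For every clique polynomial $A$, the form $A\wedge\sigma\in S_D$ meets $X$ transversally in $aD$ distinct smooth points.
\end{lemma}
\begin{proof}
Fix $\lambda\in\Sigma$ and restrict all sections to the line $X_\lambda$, with coordinates $x,y$. On this line $x$ vanishes only at $\{0,\infty\}$, and $\ell$ vanishes only at $\{-1,-\lambda\}$. The form $w=u^n\wedge1$ has degree $n-1$ and is nonzero at $\{0,\infty\}$. It vanishes at the $n-1$ distinct points $\{\sqrt\lambda\,\zeta^j,\sqrt\lambda\,\zeta^{-j}\}$, where $\zeta=\exp(\pi\sqrt{-1}/n)$ and $0<j<n$. So these are all its zeros, and they are simple.

Away from the zeros of $w$, the sections $u^n$ and $1$ are independent, so $\sigma\neq0$ there. At the $j$-th zero, normalised by $x=1$, both coordinates of $\sigma$ equal
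\[
(-1)^j\lambda^{n/2}+\tau\,|1+\sqrt\lambda\,\zeta^j|^{2k}.
\]
Since $\lambda\geq6$, this number is nonzero when $\tau>\lambda^{n/2}$.

Let $A$ be a clique polynomial. Then $A\wedge\sigma=f_0+\tau f_1$, where $f_0=x^k(A\wedge u^n)$ and $f_1=\ell^k(A\wedge1)$. As $A$ is monic, $f_1$ is nonzero at $\{0,\infty\}$, and hence so is $A\wedge\sigma$. The form $f_0$ is nonzero at $\{-1,-\lambda\}$, because the values $\prod_v(1+p_v)$ and $\prod_v(1+p_v/\lambda)$ of $A/u^n$ at $-1$ and $-\lambda$ differ. Hence $\gcd(f_0,f_1)$ divides both $A\wedge u^n$ and $A\wedge1$. By the identity
\[
w\cdot A=(A\wedge1)\cdot u^n-(A\wedge u^n)\cdot1,
\]
a multiple root of this gcd would be a multiple zero of the section $wA$. But $w$ and $A$ have only simple zeros. They have no common zero, since the zeros of $A$ are pairs of real numbers and those of $w$ are not. So the gcd is squarefree. By Bertini's theorem $f_0+\tau f_1$ is squarefree for general $\tau$.

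Consequently, the resultant of the two partial derivatives of $f_0+\tau f_1$ is a nonzero polynomial in $\mathbb{Z}[\tau]$. It is a determinant of size $2D-2$. Its entries are linear in $\tau$, with integer coefficients whose bit length is bounded by a polynomial in the size of $G$, uniformly in $A$ and $\lambda$. So its coefficients have absolute value at most $2^b$, where $b$ is a fixed polynomial in the size of $G$. By Cauchy's bound it has no root larger than $2^b+1$. Any integer $\tau$ exceeding $2^b+1$ and all $\lambda^{n/2}$ works.
\end{proof}

Fix such a $\tau$ and write $\cG_X=\cG|_X$. We have an exact sequence
\begin{equation}\label{koszul}
0\to\OO_X(-k)\xrightarrow{\ \sigma\ }\cG_X\xrightarrow{\ \wedge\sigma\ }\OO_X(D)\to0.
\end{equation}
The dualizing sheaf of $X$ is $\omega_X=\OO_X(a-3)$. We twist \eqref{koszul} by $k+a-3=d-D$ and use the connecting map $\partial$ to define
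\[
F\colon S_d\to H^0(\OO_X(d))\xrightarrow{\ \partial\ }H^1(\omega_X)\simeq\mathbb{C}.
\]

\begin{lemma}\label{annihilator}
The form $F$ is nonzero, and a rational multiple of it can be computed in polynomial time. We have $g\in F^\perp$, and for $j<k$ the map $\wedge\sigma$ is an isomorphism $H^0(\cG_X(j))\to(F^\perp/(g))_{D+j}$. Moreover $H^0(\cG_X(-1))=0$.
\end{lemma}
\begin{proof}
We use the sequence $0\to\cG(-a)\to\cG\to\cG_X\to0$ and the cohomology of $\cG$ listed above. Since $a\geq n$, we get $H^0(\cG_X(-1))=0$. We also get $H^1(\cG_X(d-D))=0$, so $F\neq0$. Furthermore $H^0(\cG(d-D))$ maps onto $H^0(\cG_X(d-D))$. So $\ker F$ is the degree $d$ part of the ideal generated by $g$ and by $u^i\wedge\sigma$ for $0\leq i\leq n$. These forms have integer coefficients, so we find $F$ up to a scalar by linear algebra over $\mathbb{Q}$.

For $f\in S_{D+j}$ consider $\partial f\in H^1(\OO_X(j-k))$. For $f'\in S_{d-D-j}$ we have $F(ff')=f'\cdot\partial f$. Now $S_{d-D-j}$ maps onto $H^0(\omega_X(k-j))$. So, by Serre duality on $X$, we have $f\in F^\perp$ exactly when $\partial f=0$. For $j<k$ we have $H^0(\OO_X(j-k))=0$, and the claim follows from \eqref{koszul}.
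\end{proof}

\subsection{Bounds on the ranks}

\begin{proposition}\label{upper}
If $G$ has a clique of size $n$, then $\rr(F)\leq r$.
\end{proposition}
\begin{proof}
Let $A$ be a clique polynomial. The $aD$ zeros of $A\wedge\sigma$ on $X$ include $W_A$. Let $Z$ be the set of the remaining $r$ zeros, and let $f\in I(Z)_d$. The rational section $fA/(A\wedge\sigma)$ of $\cG_X(d-D)$ is regular. Indeed, the zeros of the denominator are simple and lie at smooth points of $X$, and at each of them $f$ or $A$ vanishes. The map $\wedge\sigma$ sends this section to $f$, so $F(f)=0$.
\end{proof}

\begin{proposition}\label{lower}
If $F^\perp$ contains an ideal $I$ with Hilbert function $h_r$, then $W_A\subseteq X$ for some nonzero $A\in B_n$.
\end{proposition}
\begin{proof}
\emph{Step 1: sections of $\cG_X$.}
For $j<k$ let $L_j\subseteq H^0(\cG_X(j))$ be the subspace corresponding to $((I+(g))/(g))_{D+j}$ under Lemma~\ref{annihilator}. Then $S_1L_{j-1}\subseteq L_j$. Let $\delta(j)=\dim(S/(I:g))_{D+j-a}$. For $j\geq-1$ we have $h_r(D+j)=r$ and
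\[
\dim(S/(g))_{D+j}=aD+\chi(\OO_X(j)),\qquad \chi(\OO_X(j))=a(j+1)-\binom a2.
\]
The exact sequence $0\to(S/(I:g))(-a)\to S/I\to S/(I+(g))\to0$ now gives
\begin{equation}\label{dimL}
\dim L_j=\chi(\OO_X(j))+\binom n2+\delta(j)\qquad(-1\leq j<k).
\end{equation}
Since $L_{-1}=0$, we get $\delta(-1)\leq\binom a2\leq D-1-a$. By Macaulay's theorem \cite[\S4.2]{BH}, the Hilbert function $H$ of a standard graded algebra satisfies $H(i+1)\leq H(i)$ whenever $H(i)\leq i$. So $\delta(j)$ is nonincreasing for $j\geq-1$, and
\begin{equation}\label{growth}
\dim L_j-\dim L_{j-1}\leq a\qquad(0\leq j<k).
\end{equation}

\emph{Step 2: a subsheaf of $\cG_X$.}
The point $(0:0:1)$ is not on $X$, so $\pi=(x:y)\colon X\to\PP^1$ is finite. The sheaf $\pi_*\cG_X$ is a vector bundle of rank $2a$ with $H^0(\pi_*\cG_X(-1))=0$. For $0\leq j<k$ let $\cV_j\subseteq\pi_*\cG_X$ be the image of $L_j\otimes\OO_{\PP^1}(-j)$. It is a quotient of the cokernel $\cQ_j$ of
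\[
L_{j-1}\otimes\OO_{\PP^1}(-j-1)\to L_j\otimes\OO_{\PP^1}(-j),\qquad f\mapsto xf\otimes y-yf\otimes x.
\]
On each fiber this map is multiplication by a nonzero linear form in $x,y$, so it is injective. Hence $\cQ_j$ is a vector bundle with $\chi(\cQ_j(j))=\dim L_j$. By \eqref{growth} its rank is at most $a$.

On the other hand, $\cV_j$ is a sum of line bundles of nonpositive degrees, and $L_j\subseteq H^0(\cV_j(j))$. By \eqref{dimL} we get
\[
(j+1)\rk\cV_j\geq\dim L_j\geq a(j+1)-\binom a2.
\]
For $\binom a2\leq j<k$ this forces $\rk\cV_j=a$ and $\cV_j=\cQ_j$. Thus $\chi(\cV_j)=\dim L_j-aj\geq\chi(\OO_X)+\binom n2$.

Take $j=\binom a2$, so that $j+1<k$. The sheaf $\cV_{j+1}$ has rank $a$ and contains both $\cV_j$ and $z\cdot\cV_j(-1)$. Therefore the saturation of $\cV_j$ in $\pi_*\cG_X$ is stable under multiplication by $z$. So it equals $\pi_*\cL$ for an $\OO_X$-submodule $\cL\subseteq\cG_X$. The quotient $\cG_X/\cL$ is pure of dimension one, and for all $i$ we have
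\[
\chi(\cL(i))=\chi(\OO_X(i))+\binom n2+\gamma,\qquad\text{where }\gamma\geq0.
\]

\emph{Step 3: an unstable bundle on the plane.}
Let $\cE$ be the kernel of $\cG\to\cG_X/\cL$. By purity of the quotient, $\cE$ is a vector bundle of rank two. It is an extension of $\cL$ by $g\cG\simeq\cG(-a)$. Put $b=a-n+1>0$. From $\chi(\cG(i))=\chi(\OO(i))+\chi(\OO(i+n-1))-\binom n2$ we obtain
\[
\chi(\cE(i))=\chi(\OO(i))+\chi(\OO(i-b))+\gamma.
\]
Hence $c_1(\cE)=-b$ and $c_2(\cE)=-\gamma$, so $c_1(\cE)^2>4c_2(\cE)$. By the Bogomolov inequality \cite[Theorem~3.4.1]{HuL}, the bundle $\cE$ is not slope semistable. So it has a saturated subsheaf $\OO(-i)$ with $i<b/2$. We have $i\geq0$ because $H^0(\cG(-1))=0$. The corresponding section of $\cE(i)$ has a finite zero scheme, whose degree is
\[
0\leq c_2(\cE(i))=-\gamma-i(b-i).
\]
Therefore $i=\gamma=0$, and we obtain a nowhere vanishing section $A\in H^0(\cE)\subseteq B_n$ of $\cE$.

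Dividing $\cE\subseteq\cG$ by $\OO\cdot A$ gives an inclusion $\OO(-b)\subseteq\cI_{W_A}(n-1)$. It is given by a nonzero form $g'\in I(W_A)$ of degree $b+n-1=a$. Since $g\cG\subseteq\cE$, the ideal sheaf $g\cdot\cI_{W_A}$ is contained in the one generated by $g'$. As $W_A$ is finite, $g'$ divides $g$. The two forms have the same degree, so $g\in I(W_A)$.
\end{proof}

\begin{theorem}\label{ranks}
The following are equivalent:
\begin{enumerate}
\item $G$ has a clique of size $n$;
\item $\rr(F)\leq r$;
\item $\crr(F)\leq r$, or equivalently $\srr(F)\leq r$;
\item $\brr(F)\leq r$;
\item $F^\perp$ contains an ideal with Hilbert function $h_r$.
\end{enumerate}
Deciding any one of the conditions (2)--(5) for a given rational ternary form $F$ and integer $r$ is NP-hard.
\end{theorem}
\begin{proof}
The implication (1)$\Rightarrow$(2) is Proposition~\ref{upper}. The implications (2)$\Rightarrow$(3)$\Rightarrow$(4) follow from \eqref{chain}, and (4)$\Rightarrow$(5) is weak border apolarity. Finally, (5)$\Rightarrow$(1) follows from Proposition~\ref{lower} and Lemma~\ref{clique}.

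The clique problem is NP-complete \cite{Kar}. It remains so under our assumptions, since instances with $n<7$ or $a<\binom n2$ are decided in polynomial time. By Lemmas~\ref{sigma} and~\ref{annihilator}, the pair $(F,r)$ is computed from $(G,n)$ in polynomial time.
\end{proof}

\end{document}
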